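\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\overline\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\G}{\mathcal G}
\newcommand{\Lv}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Global regularity without exact regularity]{Global regularity
without exact regularity in the $\dbar$-Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that global regularity of the $\dbar$-Neumann problem does not
imply exact regularity. In every dimension $n\ge3$ we construct smoothly
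bounded pseudoconvex domains on which the Neumann operators and the
Bergman projection preserve smoothness up to the boundary, while the
projection loses as many derivatives as we wish.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega\subset\C^n$ is a bounded pseudoconvex domain with
$C^\infty$ boundary. For $s\ge0$ we write $W^s=W^s(\Omega)$ for the
$L^2$ Sobolev space of order $s$, with inner product
$\la\cdot,\cdot\ra_s$ and norm $\|\cdot\|_s$, and $A^s$ for its subspace
of holomorphic functions. The Bergman projection $P$ is the orthogonal
projection of $L^2(\Omega)$ onto $A^0$. For $1\le q\le n$ the Neumann
operator $N_q$ is the inverse of $\dbar\dbar^*+\dbar^*\dbar$ on square
integrable $(0,q)$ forms, and
$$
P=I-\dbar^*N_1\dbar .
$$
One of these operators is called {\em globally regular} if it preserves
smoothness on $\overline\Omega$, and {\em exactly regular} if it is
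bounded on $W^s$ for every $s\ge0$. [Global regularity of $P$ is
Condition R of Bell and Ligocka \cite{BL}.] Exact regularity implies
global regularity, by the Sobolev embedding theorem. The problem that
concerns us is the converse:
\begin{equation}\label{problem}
\text{\em Is a globally regular $P$, or $N_q$, always exactly regular?}
\end{equation}

This question is an old one; see \cite{BS3} and \cite[Chapter 5]{St2} for
the background. The standard sufficient conditions for global regularity
all give exact regularity. This is so for compactness \cite{KN},
\cite{Ca}, for plurisubharmonic defining functions \cite{BS2}, for
Straube's condition \cite{St1}, which contains both, and for the
condition of Liu and Straube \cite{LS} on the Diederich--Forn\ae ss
index. In the other direction, Barrett \cite{Ba}, building on work of
Kiselman \cite{Ki}, showed that exact regularity fails on the worm domains
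of \cite{DF2}. Versions in higher dimension are in \cite{BaS}. Christ
\cite{Ch} then disproved global regularity on the worm precisely by
showing that there it would force exact regularity. To our knowledge no
domain was known on which the two properties differ.

We answer (\ref{problem}) in the negative. {\em Given $n\ge3$, an integer
$k\ge0$ and $\epsilon>0$, there is a smoothly bounded pseudoconvex domain
in $\C^n$ on which $P$ and all the $N_q$ are globally regular, and yet the
projection of some function in $C^k(\overline\Omega)$ lies neither in
$W^\epsilon$ nor in $L^{2+\epsilon}$.} There are also domains on which $P$
maps $W^{s+\epsilon}$ to $W^s$ for all $s$ and $\epsilon$ but is not
exactly regular. The precise statements are Theorem \ref{main} and
Corollary \ref{cor}.

Like Fontana, Krantz and Peloso \cite{FKP}, we
make use of the Sobolev inner product, and let
Kohn's weighted estimates \cite{Ko} supply the analysis. They obtain a
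Hodge decomposition in this way. We take instead the spectral
decomposition of the Sobolev inner product on holomorphic functions. It
splits a function into pieces that live at distance about $e^{-j}$ from
the boundary, and we may then alter the Sobolev norm piece by piece. In
Section 2 we deduce that $P$ is globally regular as soon as a compactness
estimate holds for a set of $j$ of positive lower density. In Section 3 we
build Hartogs domains over the worm which have this property, but which
imitate the worm on long intervals of $j$.

Several other ideas are borrowed. Kohn's projections were compared with
$P$ by Bell and Boas \cite{BB} and by Boas and Straube \cite{BS1}. The
passage from weights to Hartogs domains is the Forelli--Rudin construction
\cite{Li}. Obstructions to compactness that occur only at sparse
frequencies appear in the work of Christ and Fu \cite{CF}. Our lower bound
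uses Kiselman's reduction to one variable, Barrett's scaling, and Christ's
device of working at an exponent outside a discrete exceptional set.

\section{Regularity from a set of good scales}

Fix a smooth defining function $\varrho$ for $\Omega$ and put
$y=-\log(-\varrho)$. We denote the variable in $\C^n$ by $Z$. For
$\psi\in C(\overline\Omega)$ and $j=0,1,\dots$ set
\begin{equation}\label{eps}
\ep_j(\psi):=\sup\Bigl\{\dist_{L^2}(\psi f,A^0):\ f\in A^0,\
\int_\Omega|f|^2e^{|y-j|/2}\le1\Bigr\}.
\end{equation}
This number measures the Hankel operator with symbol $\psi$ at distance
$e^{-j}$ from the boundary. Clearly
$\ep_j(\psi)\le e^{|i-j|/4}\ep_i(\psi)$. This section is devoted to the
following criterion.

\begin{thm}\label{criterion}
Let $K\ge1$, let $\G$ be a set of positive integers, and let $L(i)$ be the
number of elements of $\G$ in $[1,i]$. Suppose that
$\liminf L(i)/i\ge1/K$ and that, for every $t>0$,
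$$
\ep_j(e^{-t|Z|^2})\to0\quad\text{as }j\to\infty,\ j\in\G .
$$
Then $P:W^\sigma\to W^s$ is bounded whenever $s\ge0$ and $\sigma>Ks$. In
particular $P$ is globally regular.
\end{thm}

\begin{proof}
We first decompose the Sobolev inner product, and then estimate $P$ by
means of the decomposition.

{\em Step 1.} Fix an integer $M>\sigma$. By Kohn's theorem (\cite{Ko}; see
also \cite[Chapter 5]{St2}) there is $t>0$ such that the orthogonal
projection $Q$ of $L^2(\Omega,e^{-t|Z|^2})$ onto $A^0$ is bounded on
$W^M$. By interpolation it is bounded on $W^a$ for $0\le a\le M$. In this
proof $(\cdot,\cdot)$, $\|\cdot\|$ and adjoints refer to the weight
$e^{-t|Z|^2}$.

The space $A^M=Q(W^M)$ is dense in $A^0$, and the Sobolev inner product is
a closed form on it. Hence there is a self-adjoint operator $\Lambda\ge1$
in $A^0$ such that $\Lambda^M$ has domain $A^M$ and
$$
\la f,g\ra_M=(\Lambda^Mf,\Lambda^Mg).
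$$
Since $Q$ is a bounded projection on both $L^2$ and $W^M$, the spaces
$A^a$ interpolate between $A^0$ and $A^M$. Thus $\Lambda^a$ has domain
$A^a$, and $\|\Lambda^af\|\approx\|f\|_a$, for $0\le a\le M$. For $j\ge0$
let $E_j$ and $F_j$ be the spectral projections of $\Lambda$ for
$[e^j,e^{j+1})$ and $[e^j,\infty)$.

We claim that
\begin{equation}\label{shell}
\int_\Omega|f|^2e^{|y-j|/2}\le C\|f\|^2\qquad\text{if }f=E_jf .
\end{equation}
Let $\|f\|=1$. The trace inequality on the level sets of $\varrho$ gives
$$
\int_{\{y>l\}}|f|^2\le Ce^{-l}\|f\|_0\|f\|_1\le Ce^{j-l}.
$$
By the Cauchy estimates, $\|\varrho^2f\|_1\le C\|\varrho f\|$. Therefore
$$
\|\varrho f\|^2=\bigl(\Lambda^{-1}f,\Lambda Q(\varrho^2f)\bigr)
\le Ce^{-j}\|\varrho f\|,
$$
and so $\int_{\{y<l\}}|f|^2\le Ce^{2(l-j)}$. These two bounds prove
(\ref{shell}).

{\em Step 2.} Consider on $A^0$ the operators
$$
T=Qe^{t|Z|^2},\qquad S=Qe^{-t|Z|^2},\qquad R=I-ST .
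$$
All three are bounded on $A^a$ for $0\le a\le M$. Moreover $T\ge I$, and
$R^*=Qe^{t|Z|^2}(I-Q)e^{-t|Z|^2}$. Write $\ep_j=\ep_j(e^{-t|Z|^2})$.
Boundedness on $A^M$ and (\ref{shell}) give
\begin{equation}\label{matrix}
\|F_iTE_j\|+\|F_iRE_j\|\le Ce^{-M(i-j)},\qquad
\|E_jR\|=\|R^*E_j\|\le C\ep_j .
\end{equation}

Let $\|\varphi\|_\sigma\le1$, and put $f=P\varphi$, $g=Tf$ and
$x_i=\|F_if\|$. Since $Q$ annihilates $e^{t|Z|^2}(\varphi-P\varphi)$, we
have $g=Q(e^{t|Z|^2}\varphi)$. Hence $\|g\|_\sigma+\|Sg\|_\sigma\le C$.
From
$$
x_i^2\le(TF_if,F_if)=\Bigl(g-\sum_{j<i}TE_jf,\,F_if\Bigr)
$$
we obtain
\begin{equation}\label{tail}
x_i\le Ce^{-\sigma i}+C\sum_{j<i}e^{-M(i-j)}\|E_jf\| .
\end{equation}
On the other hand $f=Sg+RF_jf+\sum_{l<j}RE_lf$, so (\ref{matrix}) yields
\begin{equation}\label{piece}
\|E_jf\|\le Ce^{-\sigma j}
+C\sum_{l\le j}\min\bigl(\ep_j,e^{-M(j-l)}\bigr)x_l .
\end{equation}

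We now replace the Sobolev weight $e^{\sigma i}$ by $e^{\sigma L(i)}$. Put
$m_i=\max_{l<i}e^{\sigma L(l)}x_l$. For $l<i$ we have
$e^{\sigma L(i)}x_l\le e^{\sigma(i-l)}m_i$. Insert (\ref{piece}) in
(\ref{tail}), and write $a=i-j$, $b=j-l$. The result is
$$
e^{\sigma L(i)}x_i\le C+Cm_i\sum_{a\ge1,\ b\ge0}
e^{-(M-\sigma)a}e^{\sigma b}\min\bigl(e^{a/4}\ep_i,e^{-Mb}\bigr).
$$
By dominated convergence the sum tends to $0$ as $i\to\infty$ in $\G$.
Thus $e^{\sigma L(i)}x_i\le C+m_i/2$ for all $i\in\G$ beyond an index that
does not depend on $\varphi$. If $i\ge1$ is not in $\G$, then
$L(i)=L(i-1)$ and $x_i\le x_{i-1}$, so that $e^{\sigma L(i)}x_i\le m_i$.
For the finitely many remaining indices we use $x_i\le\|f\|\le C$. By
induction,
$$
x_i\le Ce^{-\sigma L(i)}\qquad\text{for all }i .
$$
Since $\sigma>Ks$, it follows that
$\|f\|_s^2\le C\sum e^{2si}x_i^2\le C$.
\end{proof}

\begin{remark}
Nothing is assumed about the scales outside $\G$. The modified Sobolev
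weight is constant across them, and the positivity of $T$ is enough to
carry the estimate to the next good scale.
\end{remark}

\section{Hartogs domains over the worm}

We now describe the examples. Fix $n\ge3$, $K\ge1$ and $0<s_0<1/2$, and
put $d=n-2$ and $\mu=\pi/(2s_0)$. We write
$Z=(z,w,\zeta)\in\C\times\C\times\C^d$, and
$$
\theta=\log|z|^2,\qquad\phi=|z|^2+|w|^2 .
$$
The complex Hessian of a function $v$, evaluated on a vector $\xi$, is
denoted by $\Lv v(\xi)$.

Let $\eta\ge0$ be a smooth, even, convex function whose zero set is
$[-\mu,\mu]$. The worm is the domain $D=\{r_0<0\}\subset\C^2$, where
$$
r_0=|w|^2-2\re(we^{-i\theta})+\eta(\theta).
$$
It is smoothly bounded and pseudoconvex, and its boundary is strongly
pseudoconvex off the annulus $\mathcal A=\{w=0,\ |\theta|\le\mu\}$; see
\cite{DF2}, \cite[Chapter 5]{St2}.

By \cite{DF1}, $D$ has a smooth defining function $r_1$ such that
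$-(-r_1)^\gamma$ is plurisubharmonic on $D$ for some $\gamma>0$. This
means that $v_1=-\log(-r_1)$ satisfies
$\Lv v_1(\xi)\ge\gamma|\p v_1(\xi)|^2$. The inequality survives averaging
over the rotations of $z$. We average, add $\phi$, and decrease $\gamma$.
This gives a rotation invariant function $v=-\log(-r)$, with $r$ a smooth
defining function of $D$, such that
\begin{equation}\label{v}
\Lv v(\xi)\ge\gamma\bigl(|\p v(\xi)|^2+|\xi|^2\bigr).
\end{equation}

Let $p_1$ be a large number, and set
$$
p_{j+1}=p_j^2,\qquad I_j=[p_j,Kp_j].
$$
Adding a constant to $v$, we may assume that $v\ge p_1$ on $D$. Choose a
smooth function $\chi:(0,\infty)\to[0,1]$ with the following properties.
It vanishes on $(0,p_1]$ and within distance $p_j^{3/4}$ of each $I_j$. It
equals $1$ at the points beyond $p_1$ whose distance from each $I_j$ is at
least $2p_j^{3/4}$. Finally $|\chi^{(k)}(v)|\le C_kv^{-3/4}$ for $k\ge1$,
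with $C_k$ independent of $p_1$. We define
\begin{gather}
b(v)=\chi(v)\log v,\qquad u=\sqrt v+b(v)\phi,\notag\\
\Omega=\bigl\{(z,w,\zeta):\ (z,w)\in D,\ |\zeta|^2<e^{-u(z,w)}\bigr\}.
\label{Omega}
\end{gather}
Our main result is the following.

\begin{thm}\label{main}
If $p_1$ is large, then $\Omega$ is a smoothly bounded pseudoconvex domain
in $\C^n$ with these properties.
\begin{enumerate}
\item[(i)] The operators $P,N_1,\dots,N_n$ are globally regular, and
$P:W^\sigma\to W^s$ is bounded whenever $s\ge0$ and $\sigma>Ks$.
\item[(ii)] If $s_0<s<1/2$ and
\begin{equation}\label{range}
\sigma=s\qquad\text{or}\qquad s<\sigma<Ks-(K-1)s_0,
\end{equation}
then $P$ does not map $W^\sigma$ into $W^s$.
\item[(iii)] The projection $P$ is unbounded on $W^s$ for every $s>s_0$,
and $N_1$ is not exactly regular.
\end{enumerate}
\end{thm}

For $K=1$ the loss of derivatives is arbitrarily small but not zero. Large
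values of $K$ give the next statement.

\begin{cor}\label{cor}
Let $n\ge3$, $k\in\mathbb N$ and $\epsilon>0$. There are a smoothly
bounded pseudoconvex domain $\Omega\subset\C^n$, on which
$P,N_1,\dots,N_n$ are globally regular, and a function
$\varphi\in C^k(\overline\Omega)$ such that $P\varphi$ belongs neither to
$W^\epsilon(\Omega)$ nor to $L^{2+\epsilon}(\Omega)$.
\end{cor}

We shall derive these results from three propositions.

\begin{prop}\label{geometry}
If $p_1$ is large, then
\begin{equation}\label{hessian}
\Lv u(\xi)\ge c\,\kappa\,|\xi|^2,\qquad\text{where }
\kappa:=v^{-1/2}+b(v)
\end{equation}
and $c>0$. The domain $\Omega$ is smoothly bounded and pseudoconvex, and
it is strongly pseudoconvex at the boundary points where $\zeta\ne0$.
\end{prop}

\begin{prop}\label{good}
The domain $\Omega$ satisfies the hypotheses of Theorem \ref{criterion},
with
$$
\G=\{i>p_1:\ \dist(i,I_j)\ge3p_j^{3/4}\text{ for all }j\}.
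$$
\end{prop}

\begin{prop}\label{loss}
If $s_0<s<1/2$ and (\ref{range}) holds, then the map
$\varphi\mapsto|w|^{-s}P\varphi$ is not bounded from $W^\sigma(\Omega)$ to
$L^2(\Omega)$.
\end{prop}

We use H\"ormander's theorem \cite{Ho} on $D$ in the following form. Let
$\Phi$ be smooth and strictly plurisubharmonic, and let $\alpha$ be a
closed $(0,1)$ form with
$|\alpha(\overline\xi)|^2\le\Theta\,\Lv\Phi(\xi)$ for all $\xi$, where
$\Theta e^{-\Phi}$ is integrable. Then $\dbar e=\alpha$ has a solution
with $\int|e|^2e^{-\Phi}\le\int\Theta e^{-\Phi}$.

\begin{proof}[Proof of Proposition \ref{geometry}]
Regard $U(v,\phi)=\sqrt v+b(v)\phi$ as a function of two real variables,
with $v>0$ and $\phi$ in a bounded interval. Each derivative of $b$ of
positive order is $O(v^{-3/4}\log v)$, and $b=0$ on $(0,p_1]$. For large
$p_1$ we therefore have
\begin{equation}\label{Uv}
\tfrac14v^{-1/2}\le U_v\le v^{-1/2},
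\end{equation}
and $v^{1/2}(|U_{vv}|+|b'|)$ is as small as we please for $v\ge p_1$. Now
$$
\Lv u(\xi)=U_v\Lv v(\xi)+U_{vv}|\p v(\xi)|^2
+2b'\re\bigl(\p v(\xi)\overline{\p\phi(\xi)}\bigr)+b|\xi|^2 .
$$
By (\ref{v}) and (\ref{Uv}), half of the first term absorbs the two middle
terms. This proves (\ref{hessian}). In particular $\Omega$ is
pseudoconvex.

For $\ell>0$ define $V(\ell,\phi)$ by $U(V,\phi)=\ell$. As $\ell\to\infty$
we have $V/\ell^2\to1$. Implicit differentiation and (\ref{Uv}) show that
each derivative of $V$ grows at most like a power of $\ell$. Take
$\ell=-\log|\zeta|^2$. Each derivative of $e^{-V}$ with respect to
$(z,w,\zeta)$ is then $O(e^{C\ell-\ell^2/2})$ as $\zeta\to0$. So $e^{-V}$
extends smoothly by zero across $\zeta=0$, and
\begin{equation}\label{rho}
\varrho:=r+e^{-V}
\end{equation}
is smooth for $(z,w)$ near $\overline D$ and $|\zeta|<1$. This region
contains $\overline\Omega$, and $\varrho<0$ exactly on $\Omega$. At a zero
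of $\varrho$ with $\zeta=0$ the gradients of $\varrho$ and $r$ agree, and
so do not vanish. At a zero with $\zeta\ne0$ the derivative of $\varrho$
with respect to $|\zeta|$ is positive. Hence $\varrho$ is a smooth
defining function.

Near a boundary point with $\zeta\neq0$ we may use the defining function
$\log|\zeta|^2+u$. Its complex Hessian is nonnegative and vanishes only on
multiples of the vector $(0,0,\zeta)$, which is not complex tangential.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
The integers removed on account of $I_j$ fill an interval with endpoints
$(1+o(1))p_j$ and $(K+o(1))p_j$, and only $o(p_j)$ integers are removed
before it. Hence $\G$ has lower density $1/K$. Also
\begin{equation}\label{blarge}
b(v)=\log v\qquad\text{if }|v-j|\le2\sqrt j\text{ and $j\in\G$ is large.}
\end{equation}

We use the defining function (\ref{rho}), so that
$e^{-y}=e^{-v}-e^{-V}$ and $v\le y$. Put
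$$
\tau=-\log|\zeta|^2-u=U(V,\phi)-U(v,\phi).
$$
Expand $f\in A^0$ as $\sum f_\alpha(z,w)\zeta^\alpha$, and let
$m=|\alpha|+d$. On each fiber the monomials $\zeta^\alpha$ are orthogonal
for every radial weight. The measure with density $|\zeta^\alpha|^2$ on
the fiber has mass $c_\alpha e^{-mu}$. Once it is normalized, $\tau$ is
exponentially distributed with mean $1/m$. In particular
\begin{equation}\label{moments}
\int_\Omega|f|^2\tau\le\|f\|_0^2,\qquad
\int_\Omega|f|^2\tau^2\le2\|f\|_0^2 .
\end{equation}

First let $\psi\in C^\infty(\overline D)$. We solve
$\dbar e_\alpha=f_\alpha\dbar\psi$ on $D$ with the weight $\Phi=mu$. Then
$\psi f-\sum e_\alpha\zeta^\alpha$ is holomorphic, and (\ref{hessian})
gives
\begin{equation}\label{hankel}
\dist(\psi f,A^0)^2
\le C\sum_\alpha c_\alpha\int_D\frac{|f_\alpha|^2e^{-mu}}{m\kappa}
=C\int_\Omega|f|^2\,\frac\tau\kappa
\end{equation}
whenever the right side is finite. Suppose that $j\in\G$ is large and that
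$\int|f|^2e^{|y-j|/2}\le1$. We cover $\Omega$ by three sets.

On the set where $|y-j|>\sqrt j$ we use $1/\kappa\le\sqrt y$. By
(\ref{moments}) and the Cauchy--Schwarz inequality, its contribution to
the last integral is at most
$$
\Bigl(2\sup_{|y-j|>\sqrt j}\,y\,e^{-|y-j|/2}\Bigr)^{1/2}.
$$
On the set where $|y-j|\le\sqrt j$ and $y-v\le\sqrt j$ we have
$\kappa\ge\log(j/2)$ by (\ref{blarge}). Its contribution is at most
$1/\log(j/2)$. On the set where $y-v>\sqrt j$, (\ref{Uv}) gives
$$
\tau/\kappa\le V-v=-\log(1-e^{v-y})\le2e^{-\sqrt j}.
$$
All three bounds tend to $0$. Hence $\ep_j(\psi)\to0$ along $\G$.

On $b\Omega$ the function $e^{-t|Z|^2}$ equals $\exp(-t\phi-te^{-u})$,
which is a continuous function on $\overline D$. Given $\epsilon>0$ we can
therefore find $\psi\in C^\infty(\overline D)$ with
$|e^{-t|Z|^2}-\psi|<\epsilon$ off a compact subset of $\Omega$. The mass
on that compact set of the functions in (\ref{eps}) tends to zero
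uniformly. So $\limsup\ep_j(e^{-t|Z|^2})\le\epsilon$ along $\G$.
\end{proof}

For Proposition \ref{loss} we need a reduction to one variable. On $D$
there is a holomorphic branch of $\log w$ whose imaginary part differs
from $\theta$ by less than $\pi/2$. For a large parameter $x$ we use the
coordinate
$$
\omega=X+iY:=\log w+x ,
$$
and we let $\Sigma_x\subset\C$ be its range. The point with coordinates
$(z,\omega)$ lies in $D$ if and only if $|Y-\theta|<\pi/2$ and
\begin{equation}\label{Delta}
\Delta:=2\cos(Y-\theta)-e^{X-x}-e^{x-X}\eta(\theta)>0 .
\end{equation}
By concavity, these $\theta$ form an interval $J_x(\omega)$, empty when
$\omega\notin\Sigma_x$. Set
$$
\nu_x(\omega)=\int_{J_x(\omega)}e^{d(\sqrt x-u)}\,d\theta ,
$$
and let $H_x$ be the space of holomorphic functions in
$L^2(\Sigma_x,\nu_x)$.

Consider the functions on $\Omega$ with the symmetry
\begin{equation}\label{symmetry}
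f(e^{i\alpha}z,w,e^{i\alpha'}\zeta)=e^{-i\alpha}f(z,w,\zeta),
\qquad\alpha,\alpha'\in\R .
\end{equation}
The projection $P$ commutes with these rotations, so it preserves
(\ref{symmetry}). If such an $f$ is holomorphic, then $zwf$ is independent
of $\zeta$ and locally independent of $z$. As $J_x(\omega)$ is connected,
$f=g(\omega)/(zw)$ with $g$ holomorphic on $\Sigma_x$. For any measurable
$g$,
\begin{equation}\label{isometry}
\|g(\omega)/(zw)\|_0^2=c_n\,e^{-d\sqrt x}\int|g|^2\nu_x .
\end{equation}

Finally, put $\beta=\mu+\pi/2$ and $\Sigma=\{|Y|<\beta\}$. Let $\nu(Y)$ be
the convolution of the characteristic functions of $[-\mu,\mu]$ and
$[-\pi/2,\pi/2]$.

\begin{lem}\label{planar}
Let $x_j$ be a sequence for which $\dist(x_j,I_j)$ is bounded.
\begin{enumerate}
\item[(a)] The sets $\Sigma_x$ lie in a fixed horizontal strip, and
$\nu_x\le Ce^{|X|}$ for all large $x$.
\item[(b)] We have $\nu_{x_j}\to\nu$ pointwise. On each compact subset of
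$\Sigma$ the $\nu_{x_j}$ are eventually bounded below by a positive
constant. Each compact set disjoint from $\overline\Sigma$ is eventually
disjoint from $\Sigma_{x_j}$.
\item[(c)] If $\vartheta=\vartheta(Y)$ is smooth on $\R$ and $g\in H_x$,
then the distance from $\vartheta g$ to $H_x$ in $L^2(\nu_x)$ is at most
$C\|\vartheta'g\|_{L^2(\nu_x)}$, with $C$ independent of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\theta$ is bounded on $D$, and hence so is $Y$. Since
$-r_0=e^{X-x}\Delta$, we have
$$
v=x-X-\log\Delta+O(1).
$$
Now $\Delta<2$ and $u\ge\sqrt v$. Hence
$\sqrt x-u\le(|X|+C)/\sqrt x$, which gives (a).

Let $x=x_j$. On a compact subset of
$\{|\theta|\le\mu,\ |Y-\theta|<\pi/2\}$ the function $\Delta$ is
eventually bounded below by a positive constant. There $v-x_j$ is bounded,
so $b(v)=0$ and $u-\sqrt{x_j}\to0$ uniformly. If $X$ is bounded and
$|\theta|\ge\mu+\epsilon$, then (\ref{Delta}) fails for large $j$. These
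facts and dominated convergence give (b).

For (c) let $f=g(\omega)/(zw)$. Then
$\dbar(\vartheta f)=\frac i2\vartheta'f\,d\overline\omega$. We apply
H\"ormander's theorem on $D$ with $\Phi=(n-2)u+Y^2$. Since
$\Lv\Phi(\xi)\ge\frac12|\p\omega(\xi)|^2$ and $Y$ is bounded, we obtain
$\|\vartheta f-P(\vartheta f)\|_0\le C\|\vartheta'f\|_0$. The function
$P(\vartheta f)$ satisfies (\ref{symmetry}), so (\ref{isometry}) completes
the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loss}]
Suppose that the map is bounded. By (\ref{range}) we can choose $s_1$ with
\begin{equation}\label{s1}
s_0<s_1<\min(s,2s_0),\qquad\sigma-s\le(K-1)(s-s_1).
\end{equation}
We shall rescale certain reproducing kernels at the place where they are
largest relative to $|w|^{s_1}$, and examine the limit.

{\em The kernels.} Let $p=p_j$ be large, and use the coordinate $\omega$
with $x=p$. Let $k_j\in H_p$ represent evaluation at $0$. By Lemma
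\ref{planar}(b) the norms of the $k_j$ are bounded above. Testing with
$e^{-\omega^2}$ and using (a), we see that they are bounded below. Thus
\begin{equation}\label{kernel}
c\le k_j(0)=\int|k_j|^2\nu_p\le C .
\end{equation}

Take an even $\chi_0\in C_0^\infty(-\frac14,\frac14)$, nonnegative and
equal to $1$ near $0$, and put
$$
\varphi_j=(zw)^{-1}\chi_0(|\omega|)\,\chi_0(\theta)\,
\chi_0(e^{\sqrt p/2}|\zeta|).
$$
On its support $u=\sqrt p+o(1)$, so $\varphi_j\in C_0^\infty(\Omega)$. A
derivative costs at most a factor $Ce^p$. By interpolation,
$\|\varphi_j\|_\sigma\le Ce^{\sigma p-d\sqrt p/2}$. By the mean value
property, the inner product of $g(\omega)/(zw)$ with $\varphi_j$ is a
fixed positive multiple of $e^{-d\sqrt p}g(0)$ for $g\in H_p$. Hence
$P\varphi_j$ is a fixed positive multiple of $k_j(\omega)/(zw)$. Since
$|w|=e^{X-p}$, our assumption and (\ref{isometry}) give
\begin{equation}\label{decay}
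\int|k_j|^2e^{-2sX}\nu_p\le Ce^{2(\sigma-s)p}.
\end{equation}

{\em The rescaling.} For $l\in\mathbb Z$ let
$$
B_j(l)=e^{s_1l}\Bigl(\int_{\{|X+l|\le1\}}|k_j|^2\nu_p\Bigr)^{1/2}.
$$
From (\ref{kernel}) and the mean value inequality, $B_j(0)\ge c$. From
(\ref{s1}), (\ref{kernel}) and (\ref{decay}),
$$
B_j(l)\le C\min\bigl(e^{s_1l},\,e^{(s-s_1)((K-1)p-l)}\bigr).
$$
So $B_j$ attains its maximum at an integer $l_j$ with
$-C\le l_j\le(K-1)p_j+C$. Lemma \ref{planar} therefore applies to
$x_j:=p_j+l_j$.

From now on $\omega$ is the coordinate with $x=x_j$, and
$\nu_j:=\nu_{x_j}$. We have
\begin{equation}\label{shift}
\nu_j(\omega)=\lambda_j\nu_{p_j}(\omega-l_j),\qquad
\lambda_j:=e^{d(\sqrt{x_j}-\sqrt{p_j})},
\end{equation}
and $e^{-|l_j|}\le\lambda_j\le e^{|l_j|}$. Put
$$
\gamma_j=\frac{\lambda_j^{1/2}e^{s_1l_j}}{B_j(l_j)},\qquad
h_j(\omega)=\frac{\gamma_j}{\lambda_j}\,k_j(\omega-l_j).
$$
Then $0<\gamma_j\le Ce^{|l_j|}$, and
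\begin{gather}
\int g\,\overline{h_j}\,\nu_j=\gamma_j\,g(l_j)\qquad
\text{for }g\in H_{x_j},\label{reproduce}\\
\int_{\{|X-m|\le1\}}|h_j|^2\nu_j\le e^{2s_1m}\qquad
\text{for }m\in\mathbb Z,\text{ with equality for }m=0.\label{mass}
\end{gather}
Pass to a subsequence along which $l_j$ is constant or tends to
$+\infty$, and $h_j$ converges locally uniformly on $\Sigma$ to a
holomorphic function $h$. By Fatou's lemma the inequalities (\ref{mass})
hold for $h$ and $\nu$. Hence $|h|\le Ce^{s_1X}$ on each closed substrip
of $\Sigma$.

{\em The limit equation.} Let $G_a(\omega)=e^{-(\omega-a)^2}$. We claim
that $\int G_a\overline{h_j}\nu_j\to\int_\Sigma G_a\overline h\nu$. The
integrals over a compact set $E\subset\Sigma$ converge. The integral over
the complement of $E$ is at most
$$
\Bigl(\int|G_a||h_j|^2\nu_j\Bigr)^{1/2}
\Bigl(\int_{\C\setminus E}|G_a|\nu_j\Bigr)^{1/2}.
$$
The first factor is bounded by (\ref{mass}). By Lemma \ref{planar} the
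limit of the second is small when $E$ is large. This proves the claim.

For $|Y|<\beta$, Cauchy's theorem gives
$$
\int_\R G_a(X+iY)\overline{h(X+iY)}\,dX
=\int_\R G_a(X+2iY)\overline{h(X)}\,dX .
$$
Set $\Gamma(X)=\int e^{-(X+2iY)^2}\nu(Y)\,dY$. Then (\ref{reproduce})
yields
\begin{equation}\label{convolution}
\int_\R\Gamma(X-a)\overline{h(X)}\,dX
=\lim_{j\to\infty}\gamma_je^{-(l_j-a)^2},\qquad a\in\R .
\end{equation}
The function $\Gamma$ has Gaussian decay, and for $\lambda\in\C$
\begin{equation}\label{laplace}
\int_\R\Gamma(X)e^{\lambda X}\,dX=\sqrt\pi\,e^{\lambda^2/4}\,
\frac{\sin(2\mu\lambda)\sin(\pi\lambda)}{\lambda^2}.
\end{equation}
The zeros of (\ref{laplace}) are the nonzero integers and the nonzero
integer multiples of $s_0$.

{\em The case of constant $l_j$.} Here $\gamma_j$ is bounded above and
below, and the norms of the $h_j$ in $H_{x_j}$ are bounded. Thus
$h\in L^2(\Sigma,\nu)$, and $h$ is bounded on $\R$. Together with
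$|h|\le Ce^{s_1X}$ this shows that $e^{-s_0X}h\in L^1(\R)$. Multiply
(\ref{convolution}) by $e^{-s_0a}$ and integrate in $a$. The left side
gives $0$, because (\ref{laplace}) vanishes at $s_0$. The right side gives
a positive number. This is a contradiction.

{\em The case $l_j\to+\infty$.} Now the right side of (\ref{convolution})
is $0$. So the bounded function $e^{-s_1X}\overline{h(X)}$ annihilates all
translates of $e^{s_1X}\Gamma(X)$. By (\ref{s1}) and (\ref{laplace}), the
Fourier transform of the latter has no real zero. Its translates span a
dense subspace of $L^1(\R)$ by Wiener's theorem. Hence $h=0$.

It remains to rule out the escape of the mass to the edges of the strip.
By (\ref{mass}) we may assume that the measures $|h_j|^2\nu_j\,dX\,dY$
converge vaguely to a positive measure $\mathfrak m$ on $\C$. The equality
in (\ref{mass}) and Lemma \ref{planar}(a) show that $\mathfrak m\ne0$. By
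Lemma \ref{planar}(b), and since $h=0$, the measure $\mathfrak m$ is
carried by the lines $Y=\pm\beta$.

Let $G=G_{i\beta}$, and let $\vartheta(Y)$ be smooth, equal to $0$ for
$Y\le0$ and to $1$ for $Y\ge1$. The norms of $Gh_j$ in $L^2(\nu_j)$ are
bounded. Those of $\vartheta'Gh_j$ tend to $0$, since $h_j\to0$ locally
uniformly on $\Sigma$ and (\ref{mass}) controls the tails. By Lemma
\ref{planar}(c) we may write $\vartheta Gh_j=g_j+e_j$, where
$g_j\in H_{x_j}$ has bounded norm and $\|e_j\|_{L^2(\nu_j)}\to0$. By
(\ref{shift}) the weight $\nu_j$ is bounded below on a disc of fixed
radius about $l_j$. So $|g_j(l_j)|\le C$. Applying (\ref{reproduce}) to
$Gg_j$, we find that
$$
\int\vartheta G^2|h_j|^2\nu_j
=\gamma_jG(l_j)g_j(l_j)+\int e_j\,G\,\overline{h_j}\,\nu_j
\longrightarrow0 .
$$
On the other hand, by (\ref{mass}) the left side tends to
$\int_{\{Y=\beta\}}e^{-2X^2}\,d\mathfrak m$. Thus $\mathfrak m$ vanishes
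on the line $Y=\beta$. The same argument, with $G_{-i\beta}$ and
$\vartheta(-Y)$, applies to the other line. So $\mathfrak m=0$, which is
again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{geometry} and \ref{good} and Theorem \ref{criterion}
give the assertions about $P$ in (i).

For the Neumann operators we use the theorem of Boas and Straube
\cite{BS1}. Let $P_q$ be the orthogonal projection onto the closed $(0,q)$
forms, so that $P_0=P$. On a smoothly bounded pseudoconvex domain, $N_q$
is globally regular if and only if $P_{q-1}$, $P_q$ and $P_{q+1}$ are. The
same is true for exact regularity.

Recall that a compact set has {\em property} $(\mathrm P_2)$ if for every
$M$ there is a $C^2$ function on a neighborhood of it, with values in
$[0,1]$, such that any two eigenvalues of its complex Hessian have sum at
least $M$. A compact set has this property if it is a countable union of
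compact sets that have it. If $b\Omega$ has it, then $N_q$ is compact, and
hence exactly regular, for all $q\ge2$. For these results of Sibony,
Catlin, and Kohn and Nirenberg, see \cite[Chapter 4]{St2}.

Near a compact set of strongly pseudoconvex boundary points there are
functions $\psi_M$, with values in $[0,\frac12]$, all of whose eigenvalues
are at least $M$. This takes care of the compact subsets of
$b\Omega\cap\{\zeta\ne0\}$. For compact subsets of
$(bD\setminus\mathcal A)\times\{0\}$ we use $\psi_M(z,w)+M|\zeta|^2$, with
$\psi_M$ chosen for $D$. For $\mathcal A\times\{0\}$ we use
$M(|w|^2+|\zeta|^2)$. So $b\Omega$ has property $(\mathrm P_2)$, and
$N_2,\dots,N_n$ are exactly regular. Hence so are $P_1$ and $P_2$. Since
$P_0$ is globally regular, $N_1$ is globally regular. This proves (i).

The hyperplane $w=0$ does not meet $\Omega$, so
$\dist(Z,b\Omega)\le|w|$. Hardy's inequality then gives
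\begin{equation}\label{hardy}
\bigl\||w|^{-s}f\bigr\|_0\le C\|f\|_s,\qquad0<s<1/2 .
\end{equation}
Now (ii) follows from Proposition \ref{loss} and the closed graph theorem.
If $P$ were bounded on some $W^s$ with $s>s_0$, interpolation with $L^2$
would contradict (ii). By the theorem of Boas and Straube, $N_1$ is not
exactly regular. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $0<s<\min\bigl(\frac12,\frac{\epsilon}{2+\epsilon}\bigr)$, $s_0=s/2$
and $\sigma=k+n+1$. Choose $K$ so large that (\ref{range}) holds. By
Proposition \ref{loss} and the closed graph theorem there is
$\varphi\in W^\sigma\subset C^k(\overline\Omega)$ with
$|w|^{-s}P\varphi\notin L^2$. By (\ref{hardy}),
$P\varphi\notin W^\epsilon$. Since $|w|^{-s}\in L^q(\Omega)$ for
$q=2(2+\epsilon)/\epsilon$, H\"older's inequality shows that
$P\varphi\notin L^{2+\epsilon}$.
\end{proof}

\medskip
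{\bf Final Remarks.}
When $K>1$ the loss grows with the order. Indeed, by interpolation with
$L^2$, if $P$ does not map $W^\sigma$ to $W^s$, then it does not map
$W^{\lambda\sigma}$ to $W^{\lambda s}$ for any $\lambda\ge1$. Thus
Condition R does not even imply estimates from $W^{s+m}$ to $W^s$ with $m$
independent of $s$.

The slice $\zeta=0$ of $\Omega$ is the worm. For small $s_0$ it follows
from \cite{DF2} that $\overline\Omega$ has no Stein neighborhood basis and
that the Diederich--Forn\ae ss index of $\Omega$ is small, although the
$\dbar$-Neumann problem on $\Omega$ is globally regular.

The fiber variable $\zeta$ is what allows us to switch the curvature in
(\ref{hessian}) on and off. For this reason the construction needs
$n\ge3$, and we do not know the answer to (\ref{problem}) for domains in
$\C^2$.

\end{document}
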